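\documentclass[reqno,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assump}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\logs}{\lvert\log\sigma\rvert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator*{\osc}{osc}

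\begin{document}

\title{Noise-induced passage through an unstable periodic orbit:\\
sharp asymptotics without genericity, in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the exit of a weakly perturbed dynamical system in $\R^d$ from the
basin of a stable periodic orbit or equilibrium, when the cheapest exit leads
through an unstable periodic orbit. We determine the mean exit time and the
pointwise density of the exit phase, with or without the winding number, up to
factors $1+o(1)$. The optimal paths need not be unique, isolated or
transversal. The density is an explicit mixture of periodicised Gumbel laws,
shifted by the logarithm of the noise intensity. In the generic case a single
Gumbel law remains, and the mean exit time obeys an Eyring--Kramers law with no
log-periodic factor. In the plane, the shifted density converges for every
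analytic system, but not for every smooth one.
\end{abstract}

\noindent{\small\emph{} \\
2020 \emph{Mathematics Subject Classification.} 60H10, 34F05 (primary), 60F10,
35B25 (secondary).\\
\emph{Keywords and phrases.} Exit problem, characteristic boundary, cycling,
Gumbel distribution, Eyring--Kramers law, non-reversible diffusion.}

\section{Introduction}

Weak noise eventually drives a dynamical system out of the basin of an
attractor. Freidlin--Wentzell theory~\cite{FW} gives the exponential order of
the time this takes, and places the exit near the minima of the quasipotential
on the boundary. If these minima fill an unstable periodic orbit, it does not
say where on the orbit the exit occurs. Day~\cite{Day90,Day92,Day94,Day96}
found that in the plane the exit law turns around the orbit at a speed
proportional to $\logs$ as the noise intensity $\sigma$ decreases. This effect
is known as \emph{cycling}.

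Berglund and Gentz~\cite[Theorem~2.4]{BG14}, extending~\cite{BG04}, identified
the rotating profile as a periodicised Gumbel law. Their theorem concerns
planar systems with a unique optimal path, given by a transversal intersection
of invariant manifolds. It estimates the probability of windows of fixed
length $\Delta$, with errors depending on $\Delta$ and on an auxiliary level
$\delta$. The exit rate is determined on the exponential scale only.
Berglund~\cite{Ber16} recast the result as a weak limit theorem.

Sharp exit rates for non-reversible diffusions are known when the invariant
measure is an explicit Gibbs measure~\cite{LMS19,LS22,LMN24}. Beyond that
case, Berglund~\cite{Ber21} treats double-well potentials forced at an
exponentially small frequency. Le~Peutrec, Michel and Nectoux~\cite{LMN25}
treat a stable equilibrium with a smooth quasipotential and a
non-characteristic boundary. For a general unstable periodic orbit we know only
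of formal computations~\cite{MS96,LRH00,MS01}. The first of these predicts a
rate with a model-dependent power of $\sigma$ and a factor periodic in $\logs$.

The present work determines both the exit law and the exit rate up to factors
$1+o(1)$, in every dimension, and with no hypothesis on the set of optimal
paths. The estimates hold for the density itself, so that $\delta$ and $\Delta$
disappear. We assume $C^\infty$ coefficients, which is more than is stated
in~\cite{BG14}, and we do not quantify the terms $o(1)$.

The proof computes a conserved probability current on a fixed surface around
the unstable orbit, and several of its ingredients are classical. Conditioning
the process to exit, and the Gumbel-type delay which results and which smooths
the exit law, go back to Day~\cite{Day90,Day92,Day94}; see
also~\cite{CGLM13,Bak15}. For a stable equilibrium, smoothness of the
quasipotential along minimisers is due to Day and Darden~\cite{DD85}
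(see~\cite{MQSY} for more general attractors), and WKB asymptotics of the
invariant density are due to Sheu, Day and Mikami~\cite{She86,Day87,Mik90}.
The current is a variant of the reactive current of transition path
theory~\cite{EV06}, and the error-function approximation of exit probabilities
goes back to Kramers~\cite{Kra40}.

Section~\ref{sec_res} introduces the setting, states the results and discusses
their consequences. Section~\ref{sec_geo} studies optimal paths.
Section~\ref{sec_ap} collects a priori estimates, which Section~\ref{sec_sharp}
sharpens on each side of the surface. The proofs are completed in
Section~\ref{sec_el}. The appendix contains a regularity estimate.

\section{Results}\label{sec_res}

\subsection{The setting}

Consider the stochastic differential equation
\begin{equation}
 \dd x_t=f(x_t)\dd t+\sigma g(x_t)\dd W_t
\end{equation}
in $\R^d$, $d\ge2$. The coefficients are smooth and bounded with all their
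derivatives, and $a=gg^{\mathrm T}$ is uniformly positive definite. We write
\[
 \eps=\sigma^2,\qquad |p|_a^2=p\cdot ap,\qquad
 L=\tfrac\eps2\,a:\nabla^2+f\cdot\nabla,\qquad
 H(x,p)=\tfrac12|p|_a^2+f\cdot p .
\]
The action of a path is
$\cA(\gamma)=\frac12\int(\dot\gamma-f)\cdot a^{-1}(\dot\gamma-f)\dd t$.
Let $\cD$ be a bounded domain, positively invariant under the flow of $f$, and
let $\tau$ be the first-exit time from $\cD$.

\begin{assump}\label{as1}\hfill
\begin{enumerate}
\item[(a)] All orbits of $f$ in $\cD$ converge to $\Gamma_-\subset\cD$, which is
a linearly stable equilibrium, or a linearly stable periodic orbit of period
$T_-$. We set $n=d-\dim\Gamma_-$.
\item[(b)] The boundary $\partial\cD$ contains a hyperbolic periodic orbit
$\Gamma_+$ with exactly one Floquet multiplier $\e^{\Lambda}$, $\Lambda>0$,
outside the unit circle. Near $\Gamma_+$, the boundary is the local stable
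manifold of $\Gamma_+$, and $\cD$ lies on one side of it.
\item[(c)] Let $V(x)$ be the infimum of $\cA$ over paths of any duration from
$\Gamma_-$ to $x$, and let $I$ be the constant value of $V$ on $\Gamma_+$. Then
$V>I$ on $\partial\cD\setminus\Gamma_+$.
\end{enumerate}
\end{assump}

In the situation of~\cite{BG14}, $d=2$, $\Lambda=\lambda_+T_+$, and $\cD$ is an
annulus with outer boundary $\Gamma_+$. Condition~(c) then says that the inner
boundary is the more expensive one. Corollary~\ref{cor_plane} shows that the
law of the exit phase does not even require this.

\subsection{Optimal paths and amplitudes}

The quasipotential $V$ is locally Lipschitz, but in general it is not
differentiable throughout any neighbourhood of $\Gamma_+$. The next result,
proved in Section~\ref{sec_geo}, shows that it is smooth wherever we need it.

\begin{prop}[Geometry of the exit]\label{prop_geo}\hfill
\begin{enumerate}
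\item Near $\Gamma_+$ there is a smooth function $\zeta$ with $\nabla\zeta\ne0$
and $\cD=\{\zeta>0\}$, such that $U=\zeta^2/2$ solves $H(x,-\nabla U)=0$.
Equivalently,
\begin{equation}\label{kappa}
 f\cdot\nabla\zeta=\kappa\zeta,\qquad\text{where }\kappa=\tfrac12|\nabla\zeta|_a^2 .
\end{equation}
The orbit $\Gamma_+$ is linearly stable for $f_+=f-a\nabla U$.

\item Fix small compact neighbourhoods $N\subset\operatorname{int}N'$ of
$\Gamma_+$, with smooth boundaries on which $f_+$ points strictly inwards. Let
$\Sigma=\partial N\cap\cD$ and $S=V+U$. Then $S\ge I$ in $N'$, and
\[
 \cM=\{x\in\Sigma\colon S(x)=I\}
\]
is compact and not empty.

\item There is an open set $\cR\subset\cD\cap\{V<I\}$ containing
$\Gamma_-\cup\cM$, on which $V$ is smooth and $H(x,\nabla V)=0$, with
$\nabla V\neq0$ off $\Gamma_-$. The orbits of $f_-=-f-a\nabla V$ stay in $\cR$
and converge to $\Gamma_-$, which is linearly stable for $f_-$. The Hessian of
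$V$ is positive definite transversally to $\Gamma_-$.

\item There are unique smooth positive functions $K_-$ on $\cR$ and $K_+$ on
$N'$ with
\begin{align}
 f_-\cdot\nabla\log K_-&=\dv f+(\dv a)\cdot\nabla V+\tfrac12a:\nabla^2V,
 \label{Kminus}\\
 f_+\cdot\nabla\log K_+&=\tfrac12\zeta\,a:\nabla^2\zeta,\label{Kplus}
\end{align}
such that $K_+=1$ on $\{\zeta=0\}$ and the integral of
$w=\sigma^{-n}K_-\e^{-V/\eps}$ over a small neighbourhood of $\Gamma_-$ tends to
$1$ as $\sigma\to0$.

\item The time integral of $\kappa$ over $\Gamma_+$ is $\Lambda$. Let
$\theta\colon N'\to\R/\Lambda\Z$ be any smooth map with
$f\cdot\nabla\theta=\kappa$ on $\Gamma_+$. Along the orbit of $f_+$ starting at
$x\in N'\cap\cD$, the function $\theta+\log\zeta$ has a limit $\vartheta(x)$.
The map $\hat\theta=\vartheta-\log\zeta$ extends smoothly to $N'$, equals
$\theta$ on $\Gamma_+$, and satisfies $f_+\cdot\nabla\hat\theta=\kappa$.
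\end{enumerate}
\end{prop}

We call $\theta$ the \emph{phase}, write $\theta_t=\theta(x_t)$, and take $N'$
so small that $f\cdot\nabla\theta>0$ on it. In the plane, the restriction of
$\theta$ to $\Gamma_+$ is the parametrisation used in~\cite{BG14}, up to a
constant.

\subsection{Heuristics}

The cost of an exit through $x\in\Sigma$ is $S(x)$, so $\cM$ is the set where
the optimal paths enter $N$. Before the exit, the process has density close to
$w$. From $x\in\Sigma$ it escapes directly with probability close to
$\sqrt{2/\pi}\,\sigma K_+\zeta^{-1}\e^{-U/\eps}$. If it does so, it follows
$f_+$ until $\zeta$ has order $\sigma$, which happens at phase
$\vartheta(x)+\logs$. The remaining delay has the Gumbel density
\begin{equation}
 A(s)=\exp\bigl\{-2s-\tfrac12\e^{-2s}\bigr\},\qquad\text{with periodicisation }
 Q(s)=\sum_{j\in\Z}A(s+j\Lambda).
\end{equation}

This suggests the following definitions. Let $\nu$ be the inward unit normal of
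$N$, and let $\Sigma_0\subset\Sigma\cap\cR$ be a compact neighbourhood of $\cM$
in $\Sigma$. Set
\begin{equation}\label{rate}
 k_\sigma=\sigma^{1-n}\int_{\Sigma_0}b\,\e^{-S/\sigma^2}\dd\Sigma,
 \qquad b=\sqrt{\frac2\pi}\,\frac{K_-K_+}{\zeta}\,f_+\cdot\nu>0 .
\end{equation}
Note that $\eps\log k_\sigma\to-I$. Let $\mu_\sigma$ be the image under
$\vartheta$ of the probability measure on $\Sigma_0$ proportional to
$b\,\e^{-S/\sigma^2}\dd\Sigma$, and set
\begin{equation}\label{profile}
 q_\sigma(s)=\int Q\bigl(s-\logs-y\bigr)\,\mu_\sigma(\mathrm dy).
\end{equation}
These are probability densities on $\R/\Lambda\Z$. They are Lipschitz and
bounded away from zero, uniformly in $\sigma$.

\subsection{Main results: cycling and exit rate}

\begin{theorem}[Main result]\label{thm1}
Under Assumption~\ref{as1}, the following hold as $\sigma\to0$, uniformly for
$x_0$ in compact subsets of $\cD$.
\begin{enumerate}
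\item[(a)] The distance from $x_\tau$ to $\Gamma_+$ tends to $0$ in probability.
The measure $\fP\{\theta_\tau\in\cdot\,,\,x_\tau\in N\}$ on $\R/\Lambda\Z$ has a
density satisfying
\[
 p_\sigma(s)=q_\sigma(s)\,[1+o(1)]\qquad\text{uniformly in }s .
\]
\item[(b)] The mean exit time is
\[
 \E\tau=k_\sigma^{-1}\,[1+o(1)] .
\]
Moreover $k_\sigma\tau$ is asymptotically exponential and independent of the
phase: for $\beta\ge0$ and smooth $\psi$,
\[
 \E\bigl[\e^{-\beta k_\sigma\tau}\psi(\theta_\tau);\,x_\tau\in N\bigr]
 =\frac1{1+\beta}\int\psi\,q_\sigma+o(1).
\]
\end{enumerate}
\end{theorem}

To count revolutions we need a global angle. In the setting of~\cite{BG14} it
is provided by the polar-type coordinates constructed there.

\begin{assump}\label{as2}
The attractor $\Gamma_-$ is a periodic orbit. The phase extends smoothly to a
neighbourhood of $\overline\cD$, with $f\cdot\nabla\theta>0$, and increases by
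$\Lambda$ during one revolution along $\Gamma_-$.
\end{assump}

\begin{theorem}[Exit phase with winding number]\label{thm2}
Under Assumptions~\ref{as1} and~\ref{as2}, lift $\theta_t$ to a continuous real
process. Let $\tilde p_\sigma$ be the density of
$\fP\{\theta_\tau\in\cdot\,,\,x_\tau\in N\}$ on $\R$, and let
$G(s)=\fP\{\theta_\tau>s\}$. Then
\begin{equation}\label{hazard}
 \tilde p_\sigma(s)=T_-k_\sigma\,q_\sigma(s)\,G(s)\,[1+o(1)],\qquad
 \frac{G(s+\Lambda)}{G(s)}=1-T_-k_\sigma\,[1+o(1)],
\end{equation}
uniformly in each of the following ranges:
\begin{enumerate}
\item[(a)] $\dist(x_0,\Gamma_-)\le\sigma$ and $s-\theta_0\ge C\logs$, for a
suitable constant $C$;
\item[(b)] $x_0$ in a compact subset of $\cD$ and
$s-\theta_0\ge\e^{\eta/\sigma^2}$, for any fixed $\eta>0$.
\end{enumerate}
If $\dist(x_0,\Gamma_-)\le\sigma$, then also $G(\theta_0+C\logs)\to1$, and
$\tilde p_\sigma(s)=O(k_\sigma)$ for all $s$.
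\end{theorem}

Integrating~\eqref{hazard} over a window gives a formula of the form obtained
in~\cite[Theorem~2.4]{BG14}. The decay factor per revolution, called
$\lambda_0$ there, satisfies $1-\lambda_0\sim T_-k_\sigma$. A longer transient
in case~(b) is to be expected, since a start on an optimal path lowers the
barrier for an immediate escape. We have not tried to optimise its length.

\subsection{Discussion}

The remaining dependence on $\sigma$ is that of the Laplace
integral~\eqref{rate}.

\begin{cor}[Transversal optimal paths]\label{cor_gen}
Let Assumption~\ref{as1} hold, and suppose that $\cM=\{z_1,\dots,z_l\}$ consists
of nondegenerate minima of $S|_\Sigma$. Set
$c_i=(2\pi)^{(d-1)/2}\,b(z_i)\,[\det\Hess(S|_\Sigma)(z_i)]^{-1/2}$. Then
\begin{equation}\label{EK}
 \E\tau=\frac{1+o(1)}{c_1+\dots+c_l}\;\sigma^{-\dim\Gamma_-}\,\e^{I/\sigma^2},
\end{equation}
and $p_\sigma(s+\logs)$ converges uniformly to
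$\sum_ic_iQ(s-\vartheta(z_i))/\sum_ic_i$. The hypothesis holds with $l=1$ if the
optimal path is unique and transversal, as in~\cite[Assumption~2.3]{BG14}.
\end{cor}

\begin{cor}[Planar systems]\label{cor_plane}
Let $d=2$.
\begin{enumerate}
\item[(a)] Suppose only that the unstable hyperbolic orbit $\Gamma_+$ surrounds
a linearly stable periodic orbit $\Gamma_-$, which attracts all orbits between
the two. Then Theorem~\ref{thm1}(a) holds for the exit from the interior of
$\Gamma_+$, whatever the dynamics inside $\Gamma_-$.
\item[(b)] If Assumption~\ref{as1} holds and $f,a$ are real-analytic near
$\overline\cD$, then $p_\sigma(s+\logs)$ converges uniformly. Furthermore
$k_\sigma\sim c\,\sigma^{1-n+\gamma}\e^{-I/\sigma^2}$ with $c>0$ and
$\gamma\in\{0\}\cup\{1,\frac12,\frac13,\dots\}$.
\item[(c)] There is a smooth system satisfying Assumptions~\ref{as1}
and~\ref{as2}, with $a$ the identity matrix, for which
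$\theta_\tau-s_\sigma\pmod\Lambda$ does not converge in law for any choice of
constants $s_\sigma$.
\end{enumerate}
\end{cor}

We close this section with three comments.
\begin{itemize}
\item {\bf No log-periodic prefactor.} For a planar equilibrium inside an
unstable cycle, Maier and Stein~\cite{MS96} predicted generically a rate with a
model-dependent power of $\eps$ and a factor periodic in $\lvert\log\eps\rvert$.
For elliptic noise and transversal optimal paths, \eqref{EK} shows that the
power is zero and that the factor is constant.
\item {\bf Extent of universality.} The kernel $Q$ and the shift $\logs$ are
common to all systems. By Corollary~\ref{cor_plane}(c), the dependence of
$\mu_\sigma$ on $\sigma$ cannot be removed from Theorem~\ref{thm1}.
\item {\bf Saddle points.} The proof of Theorem~\ref{thm1}(b) with $\psi=1$ uses
neither the phase nor the periodicity of $\Gamma_+$. It therefore also gives
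$\E\tau\sim1/k_\sigma$ when $\Gamma_+$ is a hyperbolic equilibrium with one
unstable direction. This is the situation treated formally in~\cite{BR16} and
left open in~\cite{LMN25}.
\end{itemize}

\section{Optimal paths}\label{sec_geo}

This section proves Proposition~\ref{prop_geo}. We use two standard facts.
\begin{itemize}
\item[(F1)] If $H(x,\nabla F)=0$ in an open set, then the action of a path in
that set is at least the increment of $F$ along it. Equality holds if and only
if $\dot\gamma=f+a\nabla F$. This follows by completing the square.
\item[(F2)] If a compact set contains no complete forward orbit of $f$, then
the least action of paths staying in it for a time $T$ tends to infinity with
$T$~\cite[Chapters~4 and~6]{FW}.
\end{itemize}

\subsection{Near the two orbits}

Let $\Gamma$ be $\Gamma_+$ or $\Gamma_-$. Along $\Gamma\times\{0\}$, the
linearised Hamilton equations of $H$ are
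\begin{equation}\label{lin}
 \dot y=(\partial f)y+ap,\qquad\dot p=-(\partial f)^{\mathrm T}p,
 \qquad\text{so that}\qquad\frac{\mathrm d}{\mathrm dt}(y\cdot p)=|p|_a^2 .
\end{equation}
Their characteristic exponents are those of $f$ and their opposites. Hence
$\Gamma\times\{0\}$ is a hyperbolic equilibrium, or a hyperbolic periodic orbit
of the flow on $\{H=0\}$. Its stable and unstable manifolds are smooth,
$d$-dimensional, Lagrangian, and contained in $\{H=0\}$.

By~\eqref{lin}, a tangent vector to the stable manifold at a point of
$\Gamma_+\times\{0\}$ satisfies $y\cdot p=-\int_0^\infty|p_t|_a^2\dd t$. In
particular $y=0$ forces $p=0$, so the manifold is a graph near $\Gamma_+$. The
closed form $p\cdot\mathrm dx$ vanishes on $\Gamma_+$ and is therefore exact.
The graph is thus $p=-\nabla U$, with $U=0$ on $\Gamma_+$. The flow on it
projects to that of $f_+$, for which $\Gamma_+$ is therefore linearly stable.

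The graph contains the local stable manifold of $f$, with $p=0$. So $U$ and
$\nabla U$ vanish on $\partial\cD$. On $\Gamma_+$ we have
$y\cdot\nabla^2U\,y=\int_0^\infty|p_t|_a^2\dd t$. This vanishes only if
$p_t\equiv0$, and then $y$ is tangent to $\partial\cD$. Hence $U$ is the square
of a defining function of $\partial\cD$ times a smooth positive function. This
gives $\zeta$ and proves Part~1.

In the same way, the unstable manifold of $\Gamma_-\times\{0\}$ is locally a
graph $p=\nabla F$, where $F$ vanishes on $\Gamma_-$ and has a transversally
positive definite Hessian. By (F1), $V=F$ near $\Gamma_-$, and $V$ is bounded
away from zero elsewhere. The flow on this graph projects to that of $-f_-$, so
$f_-$ and $f$ have the same Lyapunov exponents at $\Gamma_-$. We fix $\delta>0$
such that $\{V\le2\delta\}$ lies in this neighbourhood and does not meet $N'$.

For Part~2, following $f_+$ from $x\in N'$ towards $\Gamma_+$ costs $U(x)$, so
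$S\ge I$. Conversely, take a path from $\Gamma_-$ to $\Gamma_+$ of action at
most $I+\eta$. For small $\eta$, Assumption~\ref{as1}(c) shows that it first
meets $\partial\cD$ in the interior of $N$. If $x\in\Sigma$ is its last point
on $\partial N$ before that, (F1) gives $S(x)\le I+\eta$. Since $S=V>I$ on
$\partial N\cap\partial\cD$, Part~2 follows.

\subsection{Along the minimisers}

We now prove Part~3, by an argument of the type used in~\cite{DD85}. For
$z\in\{V=\delta\}$ let $(X,P)(z,t)$ be the Hamiltonian orbit starting at
$(z,\nabla V(z))$. The map $(X,P)$ is an immersion, and $P\ne0$.

Let $\delta<V(x)<v<I$. By Assumption~\ref{as1}(c), the set
$\{\delta\le V\le v\}$ is a compact subset of $\cD\setminus\Gamma_-$. By (F2),
nearly optimal paths to $x$ take a bounded time after their last visit to
$\{V=\delta\}$. So a minimiser from $\{V=\delta\}$ to $x$ exists. Extend it to
negative times by the flow of $f+a\nabla V$. The resulting path minimises the
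action between any two of its points, and hence is a smooth solution of the
Euler--Lagrange equations. Thus every minimiser has the form $X(z,\cdot)$, with
$X(z,t)=x$. As $x$ varies, the parameters $(z,t)$ stay locally bounded, and
their limits are again parameters of minimisers.

Call $x$ \emph{regular} if $(z,t)$ is unique and $X$ is a local diffeomorphism
at $(z,t)$. All minimisers to nearby points are then given by the local inverse
of $X$. So regular points form an open set, on which $V$ is smooth and
$\nabla V=P\circ X^{-1}$.

\begin{lemma}
If $\gamma=X(z,\cdot)$ is a minimiser on $[0,t_1]$ with $V(\gamma(t_1))<I$, then
$\gamma(t)$ is regular for $0<t<t_1$.
\end{lemma}
\begin{proof}
Any minimiser to $\gamma(t)$, continued by $\gamma$, is a minimiser to
$\gamma(t_1)$. It therefore solves the Euler--Lagrange equations, and coincides
with $\gamma$. This proves uniqueness.

Suppose that $t_0\in(0,t_1)$ is the first time at which $X$ is not a local
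diffeomorphism at $(z,t_0)$. For $t<t_0$, the tangent space of the immersion
$(X,P)$ is the graph of $\nabla^2V(\gamma(t))$. Fix a small $r>0$. Add to
$\gamma$ the piecewise affine function which equals $y$ at time $t$ and vanishes
at times $t\pm r$. Let $\cA_-(y)$ and $\cA_+(y)$ be the actions of the new path
on $[t-r,t]$ and $[t,t+r]$. Then
\[
 V(\gamma(t+r))-\cA_+(y)\le V(\gamma(t)+y)\le V(\gamma(t-r))+\cA_-(y),
\]
with equalities at $y=0$. The second derivatives of $\cA_\pm$ are bounded
uniformly in $t$. So $\nabla^2V(\gamma(t))$ stays bounded as $t\uparrow t_0$, and
the tangent space at $t_0$ is still a graph. This is a contradiction.
\end{proof}

Let $\cR$ be the union of $\{V<2\delta\}$ and the regular points. Orbits of
$f_-$ retrace minimisers, so by the lemma they stay in $\cR$ and converge to
$\Gamma_-$. If $x\in\cM$, continue a minimiser to $x$ along $f_+$, up to a point
$x'$. The total action from $\Gamma_-$ is $I-U(x')\le V(x')$, so the longer path
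is a minimiser too. Hence $x$ is regular, and Part~3 is proved.

\subsection{Transport equations}

Let $\Gamma$ be a linearly stable equilibrium or periodic orbit of a vector
field $v$, and let $c$ be a smooth function with zero time average on $\Gamma$.
Then $v\cdot\nabla u=c$ has a smooth solution on the basin of $\Gamma$, unique
up to a constant. Indeed, after solving the equation on $\Gamma$ and subtracting
an extension of that solution, we may assume that $c=0$ on $\Gamma$. If $\phi_t$
is the flow of $v$, then $c\circ\phi_t$ decays exponentially with all its
derivatives, and $u=-\int_0^\infty c\circ\phi_t\dd t$ is a solution.

On $\Gamma_-$, the right-hand side of~\eqref{Kminus} equals
$\frac12(\dv f-\dv f_-)$. Its average vanishes because $f$ and $f_-$ have the
same exponents. This gives $K_-$, which can be normalised by Laplace's method.
The right-hand side of~\eqref{Kplus} vanishes on the invariant set
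$\{\zeta=0\}$, which gives $K_+$.

Linearising~\eqref{kappa} shows that $\exp\int_{\Gamma_+}\kappa\dd t$ is the
unstable multiplier. Let $\hat\theta$ solve $f_+\cdot\nabla\hat\theta=\kappa$
with $\hat\theta=\theta$ on $\Gamma_+$. Since $f_+\cdot\nabla\log\zeta=-\kappa$,
the function $\hat\theta+\log\zeta$ is constant along $f_+$, and so equals
$\vartheta$. This completes the proof of Proposition~\ref{prop_geo}.

\medskip
We record what the transport equations achieve. Expanding in powers of $\eps$
and using~\eqref{Kminus}, we find $L^*w=\eps c_0w$ with $c_0$ smooth on $\cR$.
More generally,
\begin{equation}\label{Lhat}
 w^{-1}L^*(wR)=\hat LR+\eps c_0R,\qquad
 \hat L=\tfrac\eps2a:\nabla^2+
 \bigl(f_-+\eps\dv a+\eps\,a\nabla\log K_-\bigr)\cdot\nabla .
\end{equation}

Next let $\Psi(\xi)=\sqrt{2/\pi}\int_\xi^\infty\e^{-y^2/2}\dd y$ and
$\omega=-\Psi'/\Psi$. For $\xi\ge0$ one has
$\max\{\xi,\sqrt{2/\pi}\}\le\omega(\xi)\le\xi+1$. From $\Psi''=-\xi\Psi'$
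and~\eqref{kappa} we get
$L[\Psi(\zeta/\sigma)]=\frac\sigma2(a:\nabla^2\zeta)\Psi'(\zeta/\sigma)$. Since
$\sigma\omega(\zeta/\sigma)=\zeta+O(\sigma)$, Equation~\eqref{Kplus} shows that
$h=K_+\Psi(\zeta/\sigma)$ satisfies
\begin{equation}\label{h}
 Lh/h=O(\sigma),\qquad\eps\nabla\log h=-\nabla U+O(\sigma),\qquad
 h\le C\e^{-U/\eps}
\end{equation}
uniformly in $N'\cap\cD$. Moreover $h=1$ on $N'\cap\partial\cD$.

\section{A priori estimates}\label{sec_ap}

From now on $\sigma$ is small, and $c,C$ denote positive constants independent
of $\sigma$. A quantity is \emph{subexponential} if it is $\e^{o(1/\eps)}$.

\subsection{Large deviations}

On $\cR$ we have $f\cdot\nabla V=f_-\cdot\nabla V=-\frac12|\nabla V|_a^2$, and
$|\nabla V|^2\ge cV$ on compact subsets. We can therefore fix $C_0$ so large that
\begin{equation}\label{lyap}
 LV\le-cV,\qquad\hat LV\le-cV,\qquad\hat L\,\e^{V/2\eps}\le0
 \qquad\text{on }\{C_0\eps\le V\le\delta\},
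\end{equation}
and that the tube $\cT=\{V\le C_0\eps\}$ contains all points within distance
$\sigma$ of $\Gamma_-$. Let $\tau_\cT$ be its hitting time. Fix $\eta_0>0$ such
that $V>I+\eta_0$ on $\partial\cD\setminus N$, and set
$\bar V=\min\{V,I+\eta_0\}$.

\begin{lemma}\label{lem_ld}
There is a subexponential time $t_\sigma\ge1/\eps$ with the following
properties.
\begin{enumerate}
\item[(a)] $\fP^x\{\tau\wedge\tau_\cT>t_\sigma\}\le\e^{-1/\eps^2}$ for all
$x\in\cD$. Moreover $\fP^x\{\tau_\cT<\tau\}\to1$ uniformly on compact subsets of
$\cD$.
\item[(b)] Uniformly in $x_0\in\cT$, $t\ge0$ and $0\le v\le I+\eta_0$,
\[
 \fP\Bigl\{t<\tau,\ \max_{t\le r\le(t+1)\wedge\tau}V(x_r)\ge v\Bigr\}
 \le\fP\{\tau>t-t_\sigma\}\,\e^{-(v-o(1))/\eps}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We use the Freidlin--Wentzell bounds on bounded time intervals, which are
uniform in the starting point~\cite[Chapter~5]{FW}.

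(a) By~\eqref{lyap}, a process starting at $x\in\{V<\delta\}$ reaches
$\{V=\delta\}$ before $\cT$ with probability at most $V(x)/\delta$. It reaches
one of the two sets within time $C\logs$, with probability tending to $1$. Since
the flow of $f$ brings compact subsets of $\cD$ arbitrarily close to $\Gamma_-$,
the second claim follows.

Now let $\eta>0$. From any $x\in\overline\cD$, a path can move to one of finitely
many points of $\cD$ with action at most $\eta$, and then follow $f$ into
$\{V<\delta/4\}$ in bounded time. Hence
$\fP^x\{\tau_\cT\le1/\eps\}\ge\e^{-2\eta/\eps}$ for small $\sigma$. By the Markov
property,
$\fP^x\{\tau\wedge\tau_\cT>\e^{3\eta/\eps}\}\le\e^{-1/\eps^2}$. As $\eta$ is
arbitrary, the smallest time $t_\sigma\ge1/\eps$ with the stated property is
subexponential.

(b) Let $[v_1,v_2]$ be contained in $(0,I)$ or in $(I,I+\eta_0]$. Every point of
$\overline\cD\cap\{v_1\le V\le v_2\}$ is attracted by $\Gamma_-$ or $\Gamma_+$, so
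(F2) applies to this set. Choose $T$ such that staying in it for a time $T$
costs at least $v_2-v_1$. Consider an upcrossing of $[v_1,v_2]$ by $V(x_r)$,
completed by time $\tau$ and beginning during $[0,1]$. Either it ends by time
$T+1$, or the path stays in the above set during $[1,T+1]$. Both events are
closed and cost at least $v_2-v_1$. By a union bound, the probability of an
upcrossing within a subexponential time is at most $\e^{-(v_2-v_1-o(1))/\eps}$,
for any starting point.

To reach the level $v\le I$ from $\cT$, the process must upcross
$[\eta,v-\eta]$. To reach $v>I$, it must upcross $[\eta,I-\eta]$ and then
$[I+\eta,v]$. Here $\eta>0$ is arbitrarily small. So the probability of reaching
the level $v$ from $\cT$ by time $(t_\sigma+1)\wedge\tau$ is at most
$\e^{-(v-o(1))/\eps}$, and monotonicity makes this uniform in $v$. This is the
claim for $t\le t_\sigma$. For larger $t$, apply the Markov property at time
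$t-t_\sigma$ and use~(a).
\end{proof}

Taking $v=\delta$ in~(b) and summing over integer $t$, we get
\begin{equation}\label{late}
 \fP\{\tau\le T_\sigma\}\to0\qquad
 \text{for $x_0\in\cT$ and every subexponential }T_\sigma .
\end{equation}

Under Assumption~\ref{as2}, the processes $\e^{-\theta_t+ct}$ and
$\e^{\pm\theta_t-Ct}$, built from the lifted phase, are supermartingales up to
time $\tau$. Hence, for any starting point and $\rho\in\{t,\tau\}$,
\begin{equation}\label{drift}
 \fP\{\tau>t,\ \theta_\rho-\theta_0\le y\}\le\e^{y-ct},\qquad
 \fP\Bigl\{\max_{r\le t\wedge\tau}|\theta_r-\theta_0|\ge y\Bigr\}\le2\e^{Ct-y}.
\end{equation}
Set $M=t_\sigma^2$. By~\eqref{late} and~\eqref{drift} with $t=M^2$,
\begin{equation}\label{far}
 \fP\{\theta_\tau-\theta_0\le6M\}\to0\qquad\text{for }x_0\in\cT .
\end{equation}

\subsection{Green functions}

Let $x_0\in\cT$. From here on, $\rho$ denotes the density of the measure
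$\int_0^\infty\e^{-\alpha t}\,\fP\{x_t\in\cdot\,,\,t<\tau\}\dd t$. It solves
$(L^*-\alpha)\rho=-\delta_{x_0}$. We treat two cases in parallel.
\begin{itemize}
\item In the \emph{wrapped case}, $0\le\alpha\le\eps$ and $m=\int_\cD\rho$.
By~\eqref{late}, $m\to\infty$.
\item In the \emph{lifted case}, Assumption~\ref{as2} holds and the process is
lifted to the covering space
$\{(x,s)\in\cD\times\R\colon\theta(x)=s\bmod\Lambda\}$, on which $\theta$ is
real-valued. We take $\alpha=M^{-3}$ and set $m=T_-$.
\end{itemize}
All estimates below are uniform in $x_0\in\cT$ and in $\alpha$.

After rescaling a ball $B$ of centre $x$ and radius $\eps$ to unit size, our
equations are uniformly elliptic with bounded coefficients. The local estimates
of~\cite[Chapter~9]{GT} then give the following.
\begin{itemize}
\item[(E1)] Suppose that $(L-\alpha)u=0$ or $(L^*-\alpha)u=0$ in $B\cap\cD$, and
that $B\cap\partial\cD\subset N'$. Then
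$|u(x)|+\eps|\nabla u(x)|\le C\eps^{-d}\int_{B\cap\cD}|u|
+C\|u\|_{C^2(B\cap\partial\cD)}$. If $B\subset\cD$ and $u\ge0$, then
$\eps|\nabla u(x)|\le Cu(x)$, by Harnack's inequality.
\item[(E2)] If $\frac\eps2a:\nabla^2u+v\cdot\nabla u+v_0u=0$ in $B$, with $v$ and
$v_0$ bounded, then $\eps|\nabla u(x)|\le C\osc_Bu+C\eps\sup_B|u|$.
\end{itemize}

In the wrapped case, integrating Lemma~\ref{lem_ld}(b) gives
$\int_{\{V\ge v\}}\rho\le(m+t_\sigma)\e^{-(v-o(1))/\eps}$. In the lifted case,
the sum of $\rho$ over all lifts of a point is the wrapped density, whose mass
is at most the subexponential quantity $1/\alpha$. Using (E1), we obtain in both
cases
\begin{equation}\label{crude}
 \int_{\{V\ge\delta\}}\rho=o(m),\qquad
 \rho+\eps|\nabla\rho|\le m\,\e^{-(\bar V-o(1))/\eps}.
\end{equation}
The second bound is uniform over $\Sigma$ and over compact subsets of
$\cD\setminus\Gamma_-$.

\subsection{Regularity of the exit density}

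The next lemma will turn weak convergence into uniform convergence. It holds
for both the wrapped and the lifted phase.

\begin{lemma}\label{lem_reg}
Let $\chi\ge0$ be smooth and supported in the interior of $N'$. For $x_0$ in a
compact subset of $\cD$, the measure
$\E[\chi(x_\tau);\,\theta_\tau\in\cdot\,]$ has a density $p_\chi$ with
\[
 |p_\chi(s)|+|p_\chi'(s)|\le C\,\fP\{x_\tau\in N',\ |\theta_\tau-s|\le1\}.
\]
\end{lemma}
\begin{proof}
By a partition of unity, we may work in a small chart. Since $\partial\cD$ is
invariant and $f\cdot\nabla\theta>0$, there are coordinates $(t,y)$ with
$t=\theta$, $f\cdot\nabla y=0$ and $\cD=\{y_1>0\}$. Write $y=(y_1,y')$, and let
$\rho_0$ be the undiscounted occupation density in these coordinates. It solves
$L^*\rho_0=0$ near $\{y_1=0\}$ and vanishes on that set. The exit density is
$\frac\eps2a_{11}\partial_{y_1}\rho_0$.

In the variables $(t,\xi)$ with $\xi=y/\sigma$, the equation has the form
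required by Lemma~\ref{lem_app}. Cover the boundary by cubes of side $\sigma$ in
$y'$, apply that lemma to each of them, and sum. For a small fixed $r>0$ this
gives
\[
 |p_\chi(s)|+|p_\chi'(s)|\le C\int_{\Omega}\rho_0\dd t\dd y,\qquad
 \Omega=\{0<y_1<2\sigma,\ |t-s|<r\},
\]
where $\Omega$ is restricted to a slightly larger chart.

The process $y_1(x_t)/\sigma$ has drift $O(\sigma)$ and a diffusion coefficient
bounded below. So if $r$ is small, from any point of $\Omega$ the process exits
within time $r$, inside $N'$ and with $|\theta_\tau-s|\le1$, with probability at
least $c$. By the Markov property,
\[
 c\int_\Omega\rho_0\le\int_0^\infty
 \fP\{u<\tau\le u+r,\ x_\tau\in N',\ |\theta_\tau-s|\le1\}\dd u
 \le r\,\fP\{x_\tau\in N',\ |\theta_\tau-s|\le1\}.\qedhere
\]
\end{proof}

\section{Sharp estimates}\label{sec_sharp}

\subsection{From the attractor to the surface}

\begin{prop}[The Green function]\label{prop_in}
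Let $R=\rho/(mw)$, and let $\cK\subset\cR\setminus\Gamma_-$ be compact. In the
wrapped case,
\begin{equation}\label{R1}
 |R-1|+\eps|\nabla R|\to0
\end{equation}
uniformly on $\cK$. In the lifted case, the left-hand side is bounded on all
lifts of $\cK$, and~\eqref{R1} holds uniformly on the part where
$C_1\logs\le\theta-\theta_0\le4M$, for some constant $C_1$.
\end{prop}
\begin{proof}
By (E2), it suffices to estimate $R$ on a slightly larger compact set, which we
again call $\cK$.

\emph{Step 1: reduction to a tube.} Let $\cT'=\{V\le2C_0\eps\}$ and
$\cK'=\cK\cup\{V\le\delta\}$. Let $\Omega$ be open and relatively compact in
$\cR$, and contain the closure of the forward orbit of $\cK'$ under $f_-$. Let
$Y$ be the diffusion generated by $\hat L$, started at
$x\in\cK'\setminus\cT'$, and let $\varsigma$ be its exit time from
$\Omega\setminus\cT'$. On this set $\hat LV\le-cV$. So $\e^{ct}V(Y_t)$ is a
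supermartingale up to time $\varsigma$, and
\begin{equation}\label{expmom}
 \E\,\e^{c\varsigma}\le C/\eps .
\end{equation}
By~\eqref{Lhat} and the Feynman--Kac formula,
\[
 R(x)=\E\Bigl[\exp\Bigl\{\int_0^\varsigma(\eps c_0(Y_t)-\alpha)\dd t\Bigr\}
 R(Y_\varsigma)\Bigr].
\]
Jensen's inequality and~\eqref{expmom} give $\E\,\e^{C\eps\varsigma}\to1$ for
every $C$. So the exponential weight tends to $1$ in $L^2$.

Outside an event of probability $\e^{-c/\eps}$, the process $Y$ follows $f_-$
into $\{V<\delta/2\}$ without leaving $\Omega$. By the last inequality
in~\eqref{lyap}, it then reaches $\{V=\delta\}$ before $\cT'$ with probability at
most $\e^{-\delta/4\eps}$. On $\partial\Omega$, $R$ is at most subexponential
by~\eqref{crude}. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{FK}
 R(x)=\E\bigl[R(Y_\varsigma)\bigm|Y_\varsigma\in\partial\cT'\bigr]
 +o(1)\Bigl(1+\sup_{\partial\cT'}R\Bigr).
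\end{equation}

\emph{Step 2: boundedness.} Suppose that $\Gamma_-$ is periodic. Take tubular
coordinates $(t,y)$ such that $\Gamma_-=\{y=0\}$ and $f\cdot\nabla t=1$ on
$\Gamma_-$, and set $y=\sigma\xi$. If $\Gamma_-$ is an equilibrium, omit the
variable $t$ in what follows. On bounded sets of $\xi$, and away from $x_0$, the
equation for $R$ has the form required by Lemma~\ref{lem_app}.

On such sets $w$ has order $\sigma^{-n}$. In the wrapped case, $R$ is therefore
locally bounded in $L^1(\mathrm dt\dd\xi)$. The same holds in the lifted case,
uniformly along the orbit. To see this, let $\rho_0\ge\rho$ be the undiscounted
density, and apply Dynkin's formula
\begin{equation}\label{dynkin}
 \int\rho_0\,L[F(\theta)]=\E F(\theta_\tau)-F(\theta_0)
\end{equation}
with $F'=1/\cosh(\cdot-s)$. As $L[F(\theta)]\ge cF'(\theta)$, we get
$\int\rho_0/\cosh(\theta-s)\le C$ for all $s$.

In the variables $(t,\xi)$, the point $x_0$ stays at a positive distance from
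$\partial\cT'$. So Lemma~\ref{lem_app} bounds $R$ on $\partial\cT'$, and
then~\eqref{FK} bounds it on $\cK'\setminus\cT'$.

\emph{Step 3: limits are constant.} Take any sequence $\sigma\to0$, with
arbitrary admissible $x_0$ and $\alpha$. In the lifted case, take also phases
$s$ with $\logs\le s-\theta_0\le5M$, and translate by whole periods so that $s$
stays bounded. Along a subsequence, the rescaled point $x_0$ converges or goes
to infinity, and $R$ converges weakly to a locally finite measure $R_\infty$ in
the variables $(t,\xi)$.

The source at $x_0$ disappears in the limit. In the wrapped case it has mass
$O(1/m)$, and in the lifted case it moves to $t=-\infty$. Thus, in the sense of
distributions,
\[
 \partial_tR_\infty=\tfrac12a_\perp(t):\nabla_\xi^2R_\infty
 +\bigl(B(t)\xi\bigr)\cdot\nabla_\xi R_\infty .
\]
Here $a_\perp$ is the transversal block of $a$, and $B$ is the transversal
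linearisation of $f_-$. By interior regularity, $R_\infty$ is smooth. It is
bounded: for large $\xi$ by the pointwise bound of Step~2, and for bounded $\xi$
by the $L^1$ bound.

Consequently $R_\infty(t,\xi)=\E R_\infty(t-r,\xi_r)$ for all $r>0$, where
$\xi_r$ is a Gaussian process with exponentially stable linear drift, started at
$\xi$. For two starting points, the laws of $\xi_r$ have the same covariance,
which stays bounded below as $r\to\infty$, while their means merge. Hence
$R_\infty$ does not depend on $\xi$, and by the equation it is constant.

\emph{Step 4: the constant is $1$.} The bound of Step~2 and the Gaussian decay
of $w$ allow us to pass to the limit in integrals of $Rw$ over $\{V<\delta\}$. In
the wrapped case, \eqref{crude} gives $1=\lim\int_{\{V<\delta\}}Rw=R_\infty$.

In the lifted case, let $\chi\ge0$ be smooth and compactly supported, with
$\sum_j\chi(\cdot+j\Lambda)=1$. Apply~\eqref{dynkin} with $F'=\chi(\cdot-s)$.
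By~\eqref{far} and Step~2,
\[
 \int\rho_0\,\chi(\theta-s)\,f\cdot\nabla\theta=\Lambda+o(1).
\]
By~\eqref{drift}, replacing $\rho_0$ by $\rho$ changes the integral by at most
$C\alpha\int_0^\infty t\min\{1,\e^{6M-ct}\}\dd t=O(1/M)$. Therefore
\[
 \Lambda=T_-R_\infty\lim\int_{\{V<\delta\}}w\,f\cdot\nabla\theta,
\]
where the last integral is taken in $\cD$. Since $L^*w=\eps c_0w$, the limit of
$w\dd x$ is the invariant probability measure of $f$ on $\Gamma_-$. The integral
thus tends to $\Lambda/T_-$, and $R_\infty=1$.

\emph{Step 5: conclusion.} By Lemma~\ref{lem_app}, $R$ is equicontinuous near
$\partial\cT'$ in the variables $(t,\xi)$. So $R\to1$ uniformly on
$\partial\cT'$; in the lifted case, this holds on the part where
$\logs\le\theta-\theta_0\le5M$. By~\eqref{expmom},
$|\theta(Y_\varsigma)-\theta(Y_0)|\le C\logs$ with probability tending to $1$.
The result now follows from~\eqref{FK}.
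\end{proof}

\subsection{From the surface to the boundary}

Let $\tau'$ be the exit time from $\operatorname{int}N'\cap\cD$. For
$0\le\alpha\le\eps$ and smooth $\psi$, set
\begin{equation}\label{u}
 u(x)=\E^x\bigl[\e^{-\alpha\tau}\psi(\theta_\tau);\,\tau'=\tau\bigr].
\end{equation}
Then $(L-\alpha)u=0$, and $u=\psi(\theta)$ on
$\operatorname{int}N'\cap\partial\cD$.

\begin{prop}[The final approach]\label{prop_out}
Uniformly for $\psi$ in bounded subsets of $C^2(\R/\Lambda\Z)$, we have
$|u|\le Ch$ in $N'\cap\cD$. Uniformly on $\Sigma_0$,
\begin{equation}\label{v}
 \frac uh=\int_\R\psi\bigl(\logs+\vartheta+y\bigr)A(y)\dd y+o(1),\qquad
 \eps\nabla\frac uh=o(1).
\end{equation}
In the lifted case, let $\psi=\psi_0(\cdot-s)$, where $\psi_0\ge0$ is a fixed
smooth function of compact support. There is a constant $C_2$ such that for
$x\in\Sigma_0$, the sum of $u$ over the lifts of $x$ with $|\theta-s|>C_2\logs$
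is $o(h(x))$.
\end{prop}
\begin{proof}
Let $Z$ be the diffusion obtained by adding $\eps a\nabla\log h$ to the drift.
By~\eqref{h}, its drift is $f_++O(\sigma)$. Since $h=1$ on the boundary,
Girsanov's theorem gives
\begin{equation}\label{doob}
 \frac{u(x)}{h(x)}=\E^x\Bigl[\exp\Bigl\{\int_0^{\tau'}
 \Bigl(\frac{Lh}h(Z_t)-\alpha\Bigr)\dd t\Bigr\}\,
 \psi(\theta(Z_{\tau'}));\,Z_{\tau'}\in\partial\cD\Bigr].
\end{equation}
In the clock $r=\int_0^t\kappa(Z)\dd t'$, It\^o's formula and~\eqref{kappa} show
that $\xi=\zeta(Z)/\sigma$ satisfies
\begin{equation}\label{xi}
 \dd\xi_r=\bigl[\xi_r-2\omega(\xi_r)+O(\sigma)\bigr]\dd r+\sqrt2\dd B_r
\end{equation}
for a Brownian motion $B$. The drift is at most $-c(1+\xi_r)$. Using $1+\xi$ as a
Lyapunov function, we get $\E\,\e^{c\tau'}\le C/\sigma$ for all starting points.
As before, the weight in~\eqref{doob} therefore tends to $1$ in $L^2$. This
proves $|u|\le Ch$. It also proves the last claim, because the lifted phase of
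$Z$ changes by at most $C\logs$ with probability tending to $1$.

Now let $x$ lie in a compact subset of $\operatorname{int}N'\cap\cD$. On each
time interval of fixed length before $\tau'$, $Z$ stays close to an orbit of
$f_+$, outside an event of probability $\e^{-c/\eps}$. Since $\Gamma_+$ attracts
$N'$ and $\E\tau'=O(\logs)$, we have $Z_{\tau'}\in\partial\cD$ with probability
tending to $1$, and $\dist(Z_{\tau'},\Gamma_+)\to0$ in probability. It\^o's
formula for $\hat\theta$ then gives
\[
 \theta(Z_{\tau'})=\hat\theta(x)+r_0+o(1)\qquad\text{in probability},
\]
where $r_0$ is the time at which $\xi$ hits $0$.

Without the term $O(\sigma)$, Equation~\eqref{xi} describes the process
$\e^r(\xi_0+B_{1-\e^{-2r}})$ conditioned to hit $0$, an event of probability
$\Psi(\xi_0)$. For this process the reflection principle yields
\[
 \fP\{r_0\le\log\xi_0+y\}
 =\frac{\Psi\bigl(\xi_0\,(1-\e^{-2y}\xi_0^{-2})^{-1/2}\bigr)}{\Psi(\xi_0)}
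 \longrightarrow\exp\bigl\{-\tfrac12\e^{-2y}\bigr\}
\]
as $\xi_0\to\infty$. The limit has density $A$. By Girsanov's theorem, the term
$O(\sigma)$ changes the law of $\xi$ on $[0,1/\sigma]$ by $o(1)$ in total
variation, so the same limit holds for~\eqref{xi}. Since
$\hat\theta(x)+\log\xi_0=\vartheta(x)+\logs$, the first formula in~\eqref{v}
holds uniformly near $\Sigma_0$. The second follows from (E2).
\end{proof}

\section{Distribution of exit locations}\label{sec_el}

\subsection{The flux through the surface}

\begin{prop}[Flux formula]\label{prop_flux}
Let $x_0\in\cT$. In the wrapped case, for smooth periodic $\psi$,
\begin{equation}\label{fluxW}
 \E\bigl[\e^{-\alpha\tau}\psi(\theta_\tau);\,x_\tau\in N\bigr]
 =mk_\sigma\Bigl[\int\psi\,q_\sigma+o(1)\Bigr].
\end{equation}
In the lifted case, for $\psi=\psi_0(\cdot-s)$ as in Proposition~\ref{prop_out},
\begin{equation}\label{fluxL}
 \E\bigl[\psi(\theta_\tau);\,x_\tau\in N\bigr]
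 =T_-k_\sigma\Bigl[\int_\R\psi\,q_\sigma+o(1)\Bigr]
\end{equation}
uniformly for $C\logs\le s-\theta_0\le3M$. The left-hand side is $O(k_\sigma)$
for all $s\le\theta_0+3M$.
\end{prop}
\begin{proof}
With $u$ given by~\eqref{u}, consider the current
\[
 J[\rho,u]=\rho uf+\tfrac\eps2\bigl(\rho\,a\nabla u-u\dv(a\rho)\bigr).
\]
In $N\cap\cD$, its divergence is $\rho Lu-uL^*\rho=0$. On $N\cap\partial\cD$ we
have $\rho=0$, and the outward flux is $\psi(\theta)$ times the discounted exit
density. The surfaces $\partial N$ and $\partial\cD$ are transversal, because
$f_+$ is tangent to the second but not to the first. By the divergence theorem,
\begin{equation}\label{green}
 \E\bigl[\e^{-\alpha\tau}\psi(\theta_\tau);\,x_\tau\in N\bigr]
 =\int_\Sigma J[\rho,u]\cdot\nu\dd\Sigma .
\end{equation}

By Proposition~\ref{prop_out} and (E1), $|u|+\eps|\nabla u|\le C\e^{-U/\eps}$ on
$\Sigma$. On $\Sigma\setminus\Sigma_0$ we have $\bar V+U\ge I+c$. So
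by~\eqref{crude}, this part of $\Sigma$ contributes $o(mk_\sigma)$. On
$\Sigma_0$, Propositions~\ref{prop_in} and~\ref{prop_out} give
\[
 J[\rho,u]=m\,wh\Bigl[\frac uh\bigl(f_++\tfrac12a\nabla S\bigr)+o(1)\Bigr],
 \qquad
 wh=\sqrt{\frac2\pi}\,\sigma^{1-n}\frac{K_-K_+}\zeta\,\e^{-S/\eps}\,[1+o(1)].
\]
The measure $\e^{-S/\eps}\dd\Sigma$ concentrates on $\cM$. There $\nabla S=0$,
because $S\ge I$ in $N'$. So the term $a\nabla S$ can be dropped, and
inserting~\eqref{v} gives~\eqref{fluxW}.

In the lifted case, sum the current over all lifts of each point. For fixed
$\sigma$, the sums of $\rho$ and $u$ converge, and by local elliptic estimates so
do those of their derivatives. Hence~\eqref{green} holds for the summed current.
The sum $u^{\rm per}$ of $u$ is the function~\eqref{u} associated with
$\sum_j\psi(\cdot+j\Lambda)$. As $u\ge0$, (E1) can be summed over the lifts, and
$\Sigma\setminus\Sigma_0$ is negligible as before. On $\Sigma_0$ we have
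$\eps|\nabla u|\le Cu$, so that
\[
 J[\rho,u]=T_-J[w,u]+O\bigl(wu\,(|R-1|+\eps|\nabla R|)\bigr).
\]
The sum of the error terms is always $O(wh)$. By Propositions~\ref{prop_in}
and~\ref{prop_out}, it is $o(wh)$ if $(C_1+C_2)\logs\le s-\theta_0\le3M$. The main
terms add up to $T_-J[w,u^{\rm per}]$, whose flux we have just computed.

It remains to remove the discount. We have $\e^{-\alpha\tau}=1-O(1/M)$ on
$\{\tau\le M^2\}$, and~\eqref{drift} gives
\begin{equation}\label{slow}
 \fP\{\tau>M^2,\ \theta_\tau-\theta_0\le4M\}=o(k_\sigma).
\end{equation}
This proves the proposition.
\end{proof}

Let $N''$ be any neighbourhood of $\Gamma_+$. By Assumption~\ref{as1}(c), there
is $\eta\in(0,\eta_0]$ with $V\ge I+\eta$ on $\partial\cD\setminus N''$. Summing
Lemma~\ref{lem_ld}(b) over integer $t$, we find for $x_0\in\cT$
\begin{equation}\label{else}
 \fP\{x_\tau\notin N''\}=o(k_\sigma)\,\E\tau,\qquad
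 \fP\{x_\tau\notin N'',\ \tau\le M^2\}=o(k_\sigma).
\end{equation}

\subsection{Proof of Theorem~\ref{thm1}}

Let first $x_0\in\cT$. For $\alpha=0$ we have $m=\E\tau$. So~\eqref{fluxW} with
$\psi=1$ and~\eqref{else} give $k_\sigma\E\tau\to1$ and
$\fP\{x_\tau\notin N''\}\to0$. For $\alpha=\beta k_\sigma$ we have
$\E\,\e^{-\alpha\tau}=1-\beta mk_\sigma$. Comparing with~\eqref{fluxW} for
$\psi=1$ gives $mk_\sigma\to1/(1+\beta)$, and~(b) follows.

If $x_0$ lies in a compact subset of $\cD$, Lemma~\ref{lem_ld}(a) gives
$\E[\tau\wedge\tau_\cT]\le2t_\sigma=o(1/k_\sigma)$ and
$\fP\{\tau_\cT<\tau\}\to1$. By the strong Markov property, (b) and the
convergence of $x_\tau$ to $\Gamma_+$ extend to such $x_0$.

Finally, let $\chi$ be a cutoff as in Lemma~\ref{lem_reg}, equal to $1$ near
$\Gamma_+$. The functions $p_\chi-q_\sigma$ are uniformly Lipschitz, and tend
weakly to $0$ by~(b) with $\beta=0$. Hence they tend to $0$ uniformly. The
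indicator function of $N$ lies between two such cutoffs, and $q_\sigma$ is
bounded below. This proves~(a).\qed

\subsection{Proof of Theorem~\ref{thm2}}

Let $\psi=\psi_0(\cdot-s)$ as above. We claim that in both ranges of the theorem,
and for every neighbourhood $N''$ of $\Gamma_+$, including $N''=\R^d$,
\begin{equation}\label{weak}
 \E\bigl[\psi(\theta_\tau);\,x_\tau\in N''\bigr]
 =T_-k_\sigma G(s)\Bigl[\int_\R\psi\,q_\sigma+o(1)\Bigr].
\end{equation}
For $x_0\in\cT$ and $C\logs\le s-\theta_0\le3M$, this follows from~\eqref{fluxL},
\eqref{slow} and~\eqref{else}, since $G(s)\to1$ by~\eqref{far}. As $M$ is
subexponential, it remains to treat $s-\theta_0\ge2M$, for $x_0$ in a compact
set.

Let $G_*(y)$ be the probability that the phase reaches $y$ before time $\tau$.
Let $E_s$ be the event that the phase reaches $s-M$, and that the next visit to
$\cT$ occurs before $\tau$, at a phase within $M/2$ of $s-M$. Condition on
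reaching $s-M$ before $\tau$. By Lemma~\ref{lem_ld}(a) and~\eqref{drift}, outside
an event of probability $o(k_\sigma)$, either $E_s$ occurs or the process exits
before its phase exceeds $s-M/2$.

On $E_s$, restart the process at its visit to $\cT$. The case already treated
and~\eqref{far} give
\begin{align}
 \E\bigl[\psi(\theta_\tau);\,x_\tau\in N''\bigr]
 &=T_-k_\sigma\Bigl[\int_\R\psi\,q_\sigma+o(1)\Bigr]\fP(E_s)
 +o(k_\sigma)\,G_*(s-M),\label{ind1}\\
 G(s),\ G_*(s),\ G_*(s+M)&=[1+o(1)]\,\fP(E_s)+o(1)\,G_*(s-M).\label{ind2}
\end{align}
The second line applies to each of the three quantities, and all errors are
uniform in $s$.

Suppose that $G_*(s-M)\le2G_*(s)$. By~\eqref{ind2}, all three quantities are then
$[1+o(1)]\fP(E_s)$, and in particular $G_*(s)\le2G_*(s+M)$. The supposition is
true for $2M\le s-\theta_0\le3M$, since $G_*(s)\to1$ there by
Lemma~\ref{lem_ld}(a), \eqref{drift} and~\eqref{far}. By induction, it is true
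whenever $s-\theta_0\ge2M$. Now~\eqref{ind1} gives~\eqref{weak}.

Let $\chi$ be a cutoff equal to $1$ near $\Gamma_+$. By~\eqref{weak} with
$\psi_0\ge1$ on $[-2,2]$, and by Lemma~\ref{lem_reg}, the functions
\[
 y\mapsto\frac{p_\chi(s+y)}{T_-k_\sigma G(s)}-q_\sigma(s+y)
\]
are uniformly Lipschitz on $[-1,1]$. By~\eqref{weak} they tend weakly to $0$, and
hence uniformly. Enclosing the indicator function of $N$ between two cutoffs
gives the first formula in~\eqref{hazard}.

The second formula follows by integrating over a period. Indeed, \eqref{weak}
shows that on such an interval $G$ varies by $O(k_\sigma)G(s)$, and that exits
outside $N$ contribute $o(k_\sigma)G(s)$. The bound
$\tilde p_\sigma=O(k_\sigma)$ for the remaining values of $s$ follows from
Lemma~\ref{lem_reg}, the last statement of Proposition~\ref{prop_flux},
\eqref{slow} and~\eqref{else}.\qed

\subsection{Proofs of the corollaries}

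\begin{proof}[Proof of Corollary~\ref{cor_gen}]
The asymptotics follow from Laplace's method in~\eqref{rate}. Distinct points of
$\cM$ lie on distinct optimal heteroclinic paths, so $\cM$ is a single point if
that path is unique. Near this point, the unstable manifold of
$\Gamma_-\times\{0\}$ and the stable manifold of $\Gamma_+\times\{0\}$ are the
graphs of $\nabla V$ and $-\nabla U$. They are transversal in $\{H=0\}$ exactly
when the kernel of $\nabla^2S$ is the line spanned by $f_+$. Since
$\nabla^2S\ge0$ and $f_+$ is transversal to $\Sigma$, this means that
$\Hess(S|_\Sigma)$ is nondegenerate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_plane}]
(a) Let $\cD$ be the union of $\{V<2\delta\}$ and the open annulus between the two
orbits. Assumption~\ref{as1}(c) fails on the inner boundary. However, the proof
of~\eqref{fluxW} used it only for the following three facts, which remain true.
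\begin{itemize}
\item The set $\cM$ is compact and not empty. Here $\Sigma$ is a closed curve
separating the two orbits, and one stops paths at their first visit to
$\Gamma_+$.
\item Nearly optimal paths to $x$, with $V(x)<I$, stay in a compact subset of
$\cD$ after their last visit to $\{V=\delta\}$. This holds for $x$ in the
annulus, and only such points are needed to construct $\cR$.
\item Every point of $\overline\cD$ with $V\le I+\eta_0$ is attracted by
$\Gamma_-$ or $\Gamma_+$. Here this holds for any $\eta_0$.
\end{itemize}
So~\eqref{fluxW} with $\alpha=0$ gives
\[
 \E\bigl[\psi(\theta_\tau)\bigm|x_\tau\in\Gamma_+\bigr]=\int\psi\,q_\sigma+o(1),
\]
uniformly in $x_0\in\Gamma_-$. A process starting in a compact subset of the
interior of $\Gamma_+$ hits $\Gamma_-$ before $\Gamma_+$, with probability tending
to $1$. After each exit from $\cD$ through the inner boundary, it must return to
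$\Gamma_-$ before it can reach $\Gamma_+$. Up to an error $o(1)$, its hitting law
on $\Gamma_+$ is therefore a mixture of the above conditional laws.
Lemma~\ref{lem_reg}, whose proof is local, gives the statement on the density as
before.

(b) The invariant manifolds of an analytic system are analytic. So $\zeta$ is
analytic, and $V$ is analytic on $\cR$. Take $N=\{|\zeta|\le c\}$. Then $\Sigma$
is a closed analytic curve, and $S|_\Sigma$ is analytic near $\cM$. The set where
$S|_\Sigma-I$ vanishes to infinite order is both open and closed. If it is all of
$\Sigma$, then $\mu_\sigma$ does not depend on $\sigma$, and $\gamma=0$. Otherwise
$\cM$ consists of finitely many zeros of finite even order. If $2j$ is the largest
order, Laplace's method shows that $\mu_\sigma$ converges and that $\gamma=1/j$.

(c) In polar coordinates $(r,\varphi)$, let $\cD=\{\frac12<r<2\}$ and
$f_0=-\Phi'(r)\partial_r+\partial_\varphi$. Choose $\Phi$ with
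$\Phi(\frac12)>\Phi(2)$, such that its only critical points in $[\frac12,2]$ are
a nondegenerate minimum at $1$ and a nondegenerate maximum at $2$. Let $H_0$ be
the Hamiltonian of this system. Its quasipotential in $\cD$ is
$V_0=2(\Phi-\Phi(1))$, and $U=I_0-V_0$ with $I_0=V_0(2)$. We may take
$\theta=\Lambda\varphi/2\pi$ and $\Sigma=\{r=r_1\}$, with $r_1$ close to $2$. By
symmetry, $\vartheta-\theta$ is constant on $\Sigma$.

Let $F(\varphi)\ge0$ be smooth with $\min F=0$, and fix $1<r_0<r_1<r_2<2$. For
small $\eta>0$, the method of characteristics gives a solution $V_1$ of
$H_0(x,\nabla V_1)=0$ on $\{r_0\le r\le r_2\}$. It is $C^2$-close to $V_0$, and
$V_1=V_0+\eta F$ on $\Sigma$. Let $\chi(r)$ vanish near $r_0$ and below, and equal
$1$ near $r_1$ and above. Set
\[
 \hat V=V_0+\chi\,(V_1-V_0),\qquad
 f=f_0-H_0(x,\nabla\hat V)\frac{\nabla\hat V}{|\nabla\hat V|^2}.
\]
The correction to $f_0$ is small and supported in $\{r_0<r<r_1\}$, and we extend
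it by zero. So $U$ and $\vartheta$ are unchanged on $\Sigma$, and
$H(x,\nabla\hat V)=0$ for $r\le r_2$.

The orbits of $-f-\nabla\hat V$ lead from $\Sigma$ to $\Gamma_-$, and $\hat V$ is
larger on $\{r=r_2\}$ than anywhere on $\Sigma$. By (F1), $V=\hat V$ on $\Sigma$.
Thus $S=I_0+\eta F$ on $\Sigma$, $I=I_0$, and both assumptions hold.

Now let $F$ vanish only at $0$ and $\pi$, with
\[
 F(y)=\e^{-1/|y|},\qquad F(\pi+y)=\e^{-\beta(|y|)/|y|},\qquad
 \beta(y)=2+\sin\log\log(1/y)
\]
for small $|y|$. This function is smooth. Let $\ell=\lvert\log\eps\rvert$ and
substitute $|y|=z/\ell$. Near $\pi$ we get
$F/\eps=\exp\{\ell(1-\beta(z/\ell)/z)\}$, and $\beta(z/\ell)-\beta(1/\ell)\to0$
for each $z>0$. The range $z\ge4$ is negligible. So the integrals of
$\e^{-\eta F/\eps}$ near $0$ and near $\pi$ are equivalent to $2/\ell$ and
$2\beta(1/\ell)/\ell$ respectively.

Hence $\mu_\sigma$ concentrates near two antipodal points, and the limit points of
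the ratio of the two masses fill an interval. The modulus of the first Fourier
coefficient of $\mu_\sigma$ therefore has no limit. The corresponding modulus for
$Q$ is $|\Gamma(1+\mathrm i\pi/\Lambda)|\ne0$, where $\Gamma$ is Euler's function.
By Theorem~\ref{thm1}, $|\E\,\e^{2\pi\mathrm i\theta_\tau/\Lambda}|$ has no limit
either. This quantity is invariant under shifts of the phase, which proves the
claim.
\end{proof}

\appendix
\section{A uniform regularity estimate}

Let $B'\subset B$ be concentric boxes in the variables $(t,\xi)$, with $B'$
strictly smaller in each direction. We also allow half-boxes, obtained by
intersecting boxes centred on $\{\xi_1=0\}$ with $\{\xi_1\ge0\}$. Write
$D=(\sigma\partial_t,\nabla_\xi)$, where $0<\sigma\le1$.

\begin{lemma}\label{lem_app}
Let $u$ be a smooth solution in $B$ of
\[
 Pu:=\partial_tu-\mathsf A:D^2u-\mathsf B\cdot Du-\mathsf Cu=0,
\]
which vanishes on $\{\xi_1=0\}$ in the case of half-boxes. Suppose that, uniformly
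in $\sigma$, the matrix $\mathsf A$ is symmetric and positive definite, and the
coefficients are bounded with all their derivatives in $(t,\xi)$. Then
\[
 \|u\|_{C^j(B')}\le C_j\|u\|_{L^1(B)}
\]
for every $j$, with $C_j$ independent of $\sigma$.
\end{lemma}
\begin{proof}
Let $v$ be smooth and satisfy the boundary condition. We first show that
\begin{equation}\label{energy}
 \|\partial_tv\|_{L^2(B')}+\|Dv\|_{L^2(B')}+\|D^2v\|_{L^2(B')}
 \le C\bigl(\|Pv\|_{L^2(B)}+\|v\|_{L^2(B)}\bigr).
\end{equation}
Multiplying $Pv$ by $\chi^2v$, for a cutoff $\chi$, and integrating by parts
bounds $Dv$ on an intermediate box. With a second cutoff, $v_1=\chi v$ then solves
$\partial_tv_1-D\cdot(\mathsf ADv_1)=F$, where $\|F\|_{L^2}$ is bounded by the
right-hand side of~\eqref{energy}. Multiplying by $\partial_tv_1$ gives
\[
 \|\partial_tv_1\|_{L^2}^2=\int F\,\partial_tv_1
 +\frac12\int Dv_1\cdot(\partial_t\mathsf A)Dv_1 .
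\]
This bounds $\partial_tv_1$, and hence $D\cdot(\mathsf ADv_1)$. In the variables
$(t/\sigma,\xi)$, the last operator is uniformly elliptic with uniformly Lipschitz
coefficients. Its $H^2$ estimate~\cite[Chapter~8]{GT}, summed over unit cubes,
bounds $D^2v_1$. This proves~\eqref{energy}.

Apply~\eqref{energy} to $v=\partial^\beta u$, where $\partial^\beta$ is a
derivative in $(t,\xi)$, tangential to the boundary in the case of half-boxes.
Both $v$ and $Pv=[P,\partial^\beta]u$ are controlled by the left-hand sides
of~\eqref{energy} for derivatives of lower order. By induction, $\partial^\beta u$,
$D\partial^\beta u$ and $D^2\partial^\beta u$ are bounded in $L^2$ on smaller
boxes. Higher normal derivatives are obtained by solving the equation for
$\partial_{\xi_1}^2u$. Sobolev's inequality now gives
$\|u\|_{C^j(B')}\le C_j\|u\|_{L^2(B)}$, with constants polynomial in the inverse
of the gap between the boxes.

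Finally, $\|u\|_{L^2}\le\|u\|_{L^\infty}^{1/2}\|u\|_{L^1}^{1/2}$. For boxes
$B_1\subset B_2\subset B$ separated by a gap $r$, this yields
\[
 \|u\|_{L^\infty(B_1)}\le\tfrac12\|u\|_{L^\infty(B_2)}+Cr^{-C}\|u\|_{L^1(B)} .
\]
Iterating with gaps $r_i=c/i^2$ bounds $u$ on an intermediate box by
$C\|u\|_{L^1(B)}$, and the lemma follows.
\end{proof}

\end{document}
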